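# The Error of Regularized M-Estimators in Every Norm, without Decomposability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Negahban, Ravikumar, Wainwright and Yu bounded the Euclidean error of a regularized $M$-estimator under three conditions: decomposability of the regularizer, restricted strong convexity of the loss, and a lower bound on the regularization parameter. For Gaussian covariates with arbitrary covariance, we remove these conditions and replace the upper bound by a description of the whole error vector. For any convex regularizer with a unique minimizer, the estimator can be coupled with a proximal denoiser, provided that the denoiser has bounded risk and its degrees of freedom stay away from the sample size $n$. For least squares the two are within distance $O(\sigma/\sqrt n)$, which is optimal and does not involve the dimension $p$. For general smooth convex losses they are within $O(\sqrt{\log(n+p)/n})$. Matching upper and lower bounds in every norm follow. The main tool is a bound on the likelihood ratio between the solution of a random convex program and that of Gordon's auxiliary program.

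## 1. Introduction

When a model has about as many parameters as observations, or more, estimation must exploit structure such as sparsity or low rank. The usual method minimizes a convex loss $\mathcal L$ plus a multiple $\lambda\mathcal R$ of a convex regularizer. Since losses and regularizers can be combined in many ways, it is valuable to have theorems that treat all combinations together.

The best known such theorem is due to Negahban, Ravikumar, Wainwright and Yu [20, Theorem 1]. Suppose that the norm $\mathcal R$ is decomposable over a pair $(\mathcal M,\overline{\mathcal M}^\perp)$, that $\lambda\ge2\mathcal R^*(\nabla\mathcal L(\theta^*))$, and that restricted strong convexity (RSC) holds with curvature $\kappa$ and zero tolerance. Then
$$
\|\hat\theta-\theta^*\|^2\le 9\frac{\lambda^2}{\kappa^2}\Psi^2(\overline{\mathcal M})+\frac{4\lambda}{\kappa}\mathcal R(\theta^*_{\mathcal M^\perp}),\tag{1}
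$$
where $\mathcal R^*$ is the dual norm and $\Psi(\overline{\mathcal M})=\sup_{u\in\overline{\mathcal M}\setminus\{0\}}\mathcal R(u)/\|u\|$. They left open the treatment of smaller $\lambda$, and of regularizers such as overlapping group norms and the fused Lasso. The bound (1) is also one-sided, and says little about how the error is spread over coordinates.

### Past Work

One line of work extends (1) up to constants. Decomposability was weakened in [16, 27], and smaller $\lambda$ was treated in [7, 21]. First-order expansions were obtained in [6], and sharp rates for the Lasso in [17]. Bounds in the dual norm are known under an additional curvature condition [28, Theorem 9.24].

A second line describes the error exactly for Gaussian designs, through a denoiser whose parameters solve fixed-point equations [4, 23, 25, 26]. These results are mostly asymptotic, with $n\asymp p$. The finite-sample results closest to ours concern the Lasso [9, 19], and control Lipschitz functions of the estimator to accuracy about $n^{-1/4}$. This accuracy is uninformative for the $\ell_\infty$-error, and also for the Euclidean error of an $s$-sparse vector when $s\log p\ll\sqrt n$. Related results cover:

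- the risk under convex constraints [14];
- ridge regression in any dimension [10];
- asymptotic normality [8, 15, 18];
- dimension-free couplings for the iterates of first-order methods [22].

### Our Contributions

Theorem 1 couples the estimator itself with the denoiser, at accuracy $n^{-1/2}$ for least squares and within a logarithmic factor of this for general losses. Its constants do not depend on the regularizer, $\lambda$, $p$ or the covariance. To our knowledge, a coupling at this accuracy is new even for the Lasso. Theorem 2 shows that, for least squares, the entire debiased error vector is dominated by a standard Gaussian vector.

These results assume Gaussian covariates, the ensemble for which [20] verifies RSC in its linear models, whereas (1) is deterministic. Section 4 shows that the hypotheses of (1) alone cannot give such conclusions.

Section 2 sets up the problem, Section 3 states the main results, and Section 4 specializes them. The main proofs are in the appendices.

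## 2. Problem Formulation and Key Quantities

### 2.1 The Estimators

Given i.i.d. pairs $(X_i,y_i)$ with $X_i\in\mathbb R^p$ and $p\ge2$, let
$$
\hat\theta\in\arg\min_\theta\{\mathcal L(\theta)+\lambda\mathcal R(\theta)\},\qquad \mathcal L(\theta)=\frac1n\sum_{i=1}^n\ell(\langle X_i,\theta\rangle,y_i).\tag{2}
$$
Here $\lambda>0$ is arbitrary, and $\mathcal R$ is any finite convex function with a unique minimizer, such as a norm. If (2) has several solutions, we take the one of least norm. Write $F(\Delta)=\lambda\mathcal R(\theta^*+\Delta)$.

The covariates are $N(0,\Sigma)$ with $\Sigma\succ0$. Replacing $\theta$ by $\Sigma^{1/2}\theta$ preserves our class of regularizers, so we take $\Sigma=I$. In the original coordinates, the error norm $\|\cdot\|$ is $\|\Sigma^{1/2}\cdot\|_2$. With primes denoting derivatives in the first argument, we assume the following.

**(A1)** For a unit vector $e$, the response $y_i$ depends on $X_i$ only through $S_i=\langle X_i,e\rangle$, and is not a function of $S_i$. The target $\theta^*$ is a multiple of $e$ that minimizes the population risk.

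**(A2)** The loss is nonnegative, $\ell''$ is continuous in the first argument, and $0<\ell''\le L$. Each map $y\mapsto\ell'(t,y)$ is one-to-one. The score $\ell'(\langle X_i,\theta^*\rangle,y_i)$ is sub-Gaussian, with second moment $\sigma^2$.

These conditions cover least squares, logistic regression and pseudo-Huber regression. Put $\ell_i(t)=\ell(\langle X_i,\theta^*\rangle+t,y_i)$, and let $(S_0,\ell_0)$ be a generic copy of $(S_i,\ell_i)$. By *the model* we mean $L$ and the law of $(S_0,\ell_0)$. The model does not involve $n$, $p$, $\mathcal R$ or $\lambda$.

### 2.2 The Proximal Denoiser

For $\zeta,\tau>0$, $\mu\in\mathbb R$ and $g\sim N(0,I_p)$, define
$$
\eta=\eta(g)=\arg\min_\theta\Big\{\frac\zeta2\Big\|\theta-\theta^*-\mu e-\frac{\tau g}{\sqrt n}\Big\|^2+\lambda\mathcal R(\theta)\Big\}.\tag{3}
$$
This is a $\tau/\sqrt n$-Lipschitz function of $g$. Set
$$
a=\mathbb E\langle e,\eta-\theta^*\rangle,\qquad r^2=\mathbb E\|\eta-\theta^*-ae\|^2,\qquad \nu=\frac{\mathbb E\langle g,\eta\rangle}{\zeta\tau\sqrt n}.
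$$
The proximal map of a finite convex function is onto and firmly nonexpansive, so $r,\nu>0$.

Let $H\sim N(0,1)$ be independent of $(S_0,\ell_0)$. Let $V$ solve $V+\nu\ell_0'(V)=aS_0+rH$, and put $U=\ell_0'(V)$. The *fixed-point equations*, of the type introduced in [4, 25, 26], are
$$
\zeta^2\tau^2=\mathbb EU^2,\qquad \zeta r=\mathbb E[HU],\qquad \zeta(a-\mu)=\mathbb E[S_0U].\tag{4}
$$

**Example 1 (Gaussian least squares).** Let $y=X\theta^*+w$ with independent noise $w\sim N(0,\sigma^2I_n)$, and let $\ell(t,y)=(t-y)^2/2$. Then (4) reduces to $\mu=0$ and
$$
\tau^2=\sigma^2+\mathbb E\|\eta-\theta^*\|^2,\qquad \zeta=\frac1{1+\nu}=1-\frac{\mathrm{df}}n,\tag{5}
$$
where $\mathrm{df}=\sqrt n\,\mathbb E\langle g,\eta\rangle/\tau$ is the number of degrees of freedom of the denoiser.

### 2.3 Relation to Decomposability

Let $\mathcal R$ be a norm. For any $\theta$ and any $z\in\lambda\partial\mathcal R(\theta)$,
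$$
F(\Delta)-F(0)\ge\langle z,\Delta\rangle-2\lambda\mathcal R(\theta^*-\theta).\tag{6}
$$
So if the first-order Taylor error of $\mathcal L$ about $\theta^*$ is at least $\kappa\|\hat\theta-\theta^*\|^2$ at $\hat\theta$, optimality gives, for every $\lambda$ and every design,
$$
\|\hat\theta-\theta^*\|^2\le\frac1{\kappa^2}\operatorname{dist}^2\big(-\nabla\mathcal L(\theta^*),\lambda\partial\mathcal R(\theta)\big)+\frac{4\lambda}\kappa\mathcal R(\theta^*-\theta).
$$
Bounds of this kind are familiar [21], and suggest the quantity
$$
\mathcal E(\theta)=\mathbb E\operatorname{dist}^2\big(2\sigma g/\sqrt n,\lambda\partial\mathcal R(\theta)\big)+2\lambda\mathcal R(\theta^*-\theta).
$$

Under decomposability, the directional derivative at $\theta\in\mathcal M$ satisfies
$$
\mathcal R'(\theta;u)\ge\mathcal R(u_{\overline{\mathcal M}^\perp})-\mathcal R(u_{\overline{\mathcal M}})\ge\mathcal R(u)-2\Psi(\overline{\mathcal M})\|u\|.
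$$
Thus the dual unit ball lies within $2\Psi(\overline{\mathcal M})$ of $\partial\mathcal R(\theta)$, which recovers (1). If $\lambda\ge2\sigma\mathcal R^*(g)/\sqrt n$ with probability at least $1/2$, Gaussian isoperimetry also gives
$$
\mathcal E(\theta^*_{\mathcal M})\le8\lambda^2\Psi^2(\overline{\mathcal M})+2\lambda\mathcal R(\theta^*_{\mathcal M^\perp})+4\sigma^2/n.\tag{7}
$$

**Proposition 1.**

(a) *For Gaussian least squares, (5) has a unique solution for every $\mathcal R$, $\lambda$, $n$ and $p$.*

(b) *Assume (A1) and (A2), and let $\mathcal R$ be a norm. There are $c_0,C>0$, depending only on the model, such that if $\mathcal E(\theta)\le c_0$ for some $\theta$, then (4) has a solution with $a^2+r^2+\nu\le C\mathcal E(\theta)$.*

## 3. Bounds for General M-Estimators in Every Norm

**Theorem 1.** *Fix $K\ge1$ and $t\ge1$.*

(a) *Assume (A1) and (A2), and let $\eta$ be given by a solution of (4) with $a^2+r^2+\nu^2\le K^2$. There are $c,C>0$, depending only on $K$ and the model, with the following property. If $t+\log(n+p)\le cn$, then $\hat\theta$ and $\eta$ can be coupled so that*
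$$
\|\hat\theta-\eta\|\le C\sqrt{\frac{t+\log(n+p)}n}\tag{8}
$$
*with probability at least $1-Ce^{-t}$.*

(b) *For Gaussian least squares, suppose that $\tau\le K\sigma$, and put $\bar\zeta=\max\{\zeta,n^{-1/2}\}$. There are $c,C>0$, depending only on $K$, with the following property. If $t\le cn\bar\zeta$, then $\hat\theta$ and $\eta$ can be coupled so that*
$$
\|\hat\theta-\eta\|\le C\sigma\sqrt{\frac t{n\bar\zeta}}\tag{9}
$$
*with probability at least $1-C\bar\zeta^{-1}e^{-t}$.*

**Remarks.**

(a) By (7) and Proposition 1, the theorem applies whenever the rate in (1) is below a small constant. It also applies when $\mathcal R$ is not decomposable, when $\lambda$ is small, and when the estimator is inconsistent.

(b) If $\mathrm{df}\le0.9n$, say, the distance in (9) is of order $\sigma/\sqrt n$, the error of estimating a single parameter. This order is optimal. Take $p=n/2$, let $\mathcal R$ be a norm, and let $\lambda\downarrow0$. Then $\|\hat\theta-\theta^*\|^2/\sigma^2$ has the law $\chi^2_p/\chi^2_{n-p+1}$, while $\|\eta-\theta^*\|^2/\sigma^2$ has the law $2\chi_p^2/n$. These are asymptotically normal with variances $8/n$ and $4/n$, so no coupling achieves $o_P(\sigma/\sqrt n)$.

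(c) Part (b) needs no lower bound on $\zeta$. It therefore covers estimators that nearly interpolate the data, with accuracy at worst of order $\sigma n^{-1/4}\sqrt{\log n}$.

Gaussian concentration of Lipschitz functions of $\eta$ gives a two-sided replacement for (1).

**Corollary 1.** *In either setting of Theorem 1, let $N$ be a seminorm with $N\le\|\cdot\|$. After enlarging $C$, with the stated probability,*
$$
\big|N(\hat\theta-\theta^*)-\mathbb EN(\eta-\theta^*)\big|
$$
*is at most the right-hand side of (8) or (9), respectively.*

For least squares, the coupling rests on an inequality that involves no fixed-point equations. Define
$$
\hat\tau^2=\sigma^2+\|\hat\theta-\theta^*\|^2,\qquad \hat\zeta=\frac{\|y-X\hat\theta\|}{\hat\tau\sqrt n},\qquad \hat g=\frac{\sqrt n}{\hat\tau}\Big(\hat\theta+\frac{X^T(y-X\hat\theta)}{n\hat\zeta}-\theta^*\Big).
$$
Thus $\hat\zeta^2$ is the ratio of training error to test error, and $\hat g$ is the standardized error of an oracle debiased estimator. The optimality conditions say that $\hat\theta$ is exactly the denoiser (3), with $\mu=0$ and $(\hat\zeta,\hat\tau,\hat g)$ in place of $(\zeta,\tau,g)$.

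**Theorem 2.** *For Gaussian least squares, for every $\mathcal R,\lambda,n,p,\theta^*$ and every Borel function $\phi\ge0$,*
$$
\mathbb E\Big[\max\{\hat\zeta,(\pi n)^{-1}\}^{1/2}\phi(\hat g)\Big]\le2\,\mathbb E\phi(g).
$$

For example, $\mathbb P(\hat g\in B,\ \hat\zeta\ge1/4)\le4\,\mathbb P(g\in B)$ for every Borel set $B\subseteq\mathbb R^p$.

## 4. Convergence Rates for Structured Regression

We now specialize to Gaussian least squares with a norm regularizer.

**Corollary 2.** *There are universal constants $c,C>0$ with the following property. Suppose that $\mathcal E(\theta)\le c\sigma^2$ for some $\theta$, and let $N$ be a seminorm with $N\le\Lambda\|\cdot\|$. Then for $1\le t\le cn$, with probability at least $1-Ce^{-t}$,*
$$
N(\hat\theta-\theta^*)\le2\lambda\max_{\mathcal R^*(z)\le1}N(z)+\frac{2\sigma}{\sqrt n}\mathbb EN(g)+C\Lambda\sigma\sqrt{\frac tn}.
$$

*Proof.* After rescaling to $\sigma=1$, the model is fixed. Proposition 1 then gives $\tau\le2\sigma$ and $\zeta\ge1/2$. By (3), $\eta-\theta^*=\tau g/\sqrt n-\lambda z/\zeta$ for some $z$ with $\mathcal R^*(z)\le1$. Apply Corollary 1. ∎

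Taking $N=\mathcal R^*$ and using (7), with $\lambda$ of the order of the last column, gives the following rates for isotropic designs.

| Structure | Sample size | Error norm | Rate |
|---|---|---|---|
| $s$-sparse | $s\log p$ | $\ell_\infty$ | $\sigma\sqrt{\log p/n}$ |
| $s$ of $J$ groups of size $m$ | $s(m+\log J)$ | largest group $\ell_2$-norm | $\sigma\sqrt{(m+\log J)/n}$ |
| rank $k$, size $p_1\times p_2$ | $k(p_1+p_2)$ | operator norm | $\sigma\sqrt{(p_1+p_2)/n}$ |

Bounds like the first were known from arguments specific to the Lasso [15]. Here all three follow from one theorem, which also determines each error up to $O(\sigma/\sqrt n)$.

A bound $\mathcal R^*(\hat\theta-\theta^*)\lesssim\lambda$ implies the rate in (1) when $\theta^*\in\mathcal M$. Indeed, $\|\Delta\|^2\le\mathcal R(\Delta)\mathcal R^*(\Delta)$, and $\mathcal R(\Delta)\le4\Psi(\overline{\mathcal M})\|\Delta\|$ on the cone of [20, Lemma 1].

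Conversely, the dual-norm bound does not follow from the hypotheses of (1). Let $\theta^*$ have large positive entries in its first $s$ coordinates and zeros elsewhere. Take
$$
\mathcal L(\theta^*+\Delta)=\tfrac12\Delta^TQ\Delta,\qquad Q^{-1}=I+\tfrac12(e_1v^T+ve_1^T),\qquad v=\frac{e_2+\dots+e_s}{\sqrt{s-1}}.
$$
This loss is globally strongly convex and $\nabla\mathcal L(\theta^*)=0$. Yet with $\mathcal R=\|\cdot\|_1$, the first coordinate of the error has size $\lambda(1+\frac12\sqrt{s-1})$.

## 5. Discussion

For Gaussian covariates, the error of a regularized $M$-estimator is that of a denoiser, up to the error of estimating one parameter (with a logarithmic factor for general losses). Decomposability is then one way to evaluate the denoiser. For overlapping groups or the fused Lasso, results on the denoising problem transfer directly to regression.

Several questions remain. We have not removed the logarithm from (8), and we do not know whether $n^{-1/4}$ is optimal near interpolation. Our proofs do not cover nonsmooth losses or non-Gaussian covariates.

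## Appendix A. Comparison of Laws

We compare the optimality conditions of (2) with those of Gordon's auxiliary program [13, 23, 26]. Gordon's inequality compares optimal values; we instead compare the densities of the solutions, using the area formula. Such Kac–Rice calculations have been applied to empirical risks at exponential accuracy [2]. The comparison is also akin to that between the kinematic and Steiner formulas in [1].

Write $x^\circ=x/\|x\|$, and let $\Pi_x$ be the projection onto $x^\perp$. We often use the identity
$$
\langle k_1x_1^\circ-k_2x_2^\circ,x_1-x_2\rangle=(k_1-k_2)(\|x_1\|-\|x_2\|)+\tfrac12(k_1\|x_2\|+k_2\|x_1\|)\|x_1^\circ-x_2^\circ\|^2.\tag{10}
$$
The next lemma is a variant of the Godsil–Gutman identity [12].

**Lemma 1.** *Let $M+M^T\succeq0$, and let $I,J$ be disjoint index sets with coordinate projections $\Pi_I,\Pi_J$. Let $c_{kl}$ be the sum of the principal minors of $M$ obtained by deleting $k$ indices in $I$ and $l$ in $J$. Let $B$ be skew-symmetric, with independent $N(0,1)$ entries on $I\times J$ and zeros outside $(I\times J)\cup(J\times I)$. Then $c_{kl}\ge0$, and*
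$$
\det(M+s\Pi_I+s'\Pi_J)=\sum_{k,l}c_{kl}s^k(s')^l,\qquad \mathbb E\det(M+B)=\sum_kk!\,c_{kk}.
$$

*Proof.* Each principal submatrix has eigenvalues with nonnegative real parts, so $c_{kl}\ge0$. The first formula follows from multilinearity. In the expansion of $\det(M+B)$, a term has mean zero unless each factor $B_{ij}$ is paired with $B_{ji}$. Such a pair is a transposition, and contributes $-\mathbb EB_{ij}B_{ji}=1$. The sum therefore runs over partial matchings between $I$ and $J$, and two $k$-sets can be matched in $k!$ ways. ∎

### A.1 Proof of Theorem 2

Put $G=[X,-w/\sigma]$ and $x=(\theta-\theta^*,\sigma)$. The estimator minimizes $\frac12\|Gx\|^2+f(x)$, where $f=nF$ on the hyperplane $\{x_{p+1}=\sigma\}$ and $f=\infty$ elsewhere. Its residual is almost surely nonzero, since otherwise the minimizer of $\mathcal R$ would interpolate the data. Define
$$
\gamma=\|Gx^\circ\|,\qquad v=G^T(Gx)^\circ,\qquad \tilde g=\sqrt n\,x^\circ-v .
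$$
At the solution, $\gamma=\sqrt n\hat\zeta$ and the first $p$ coordinates of $\tilde g$ form $\hat g$. With $g\sim N(0,I_{p+1})$, we prove the stronger statement
$$
\mathbb E\frac{\phi(\tilde g)}{\Omega(\gamma)}\le\mathbb E\phi(g),\qquad \Omega(\gamma)=2\min\big\{\sqrt{\pi n},(\sqrt n/\gamma)^{1/2}\big\}.\tag{11}
$$

Suppose first that $f$ is strongly convex with Lipschitz gradient. Let $Z$ and $\widetilde Z$ be the gradients of
$$
f(x)+\tfrac12\|Gx\|^2\qquad\text{and}\qquad f(x)+\tfrac12\big(\sqrt n\|x\|-\langle g,x\rangle\big)_+^2 .
$$
Both are bijections of $\mathbb R^{p+1}$, locally Lipschitz away from the origin. Fix $x\ne0$ at which $\nabla^2f$ exists.

In the first problem, $v=\gamma x^\circ-g_\perp$ and $G^TG=vv^T+W^TW$. Here $\gamma\sim\chi_n$, $g_\perp\sim N(0,\Pi_x)$, and $W$ has $n-1$ independent $N(0,\Pi_x)$ rows. These three variables are independent. In the second problem, write $g=\sqrt nx^\circ-v$ with $v=\gamma x^\circ-g_\perp$, so that now $\gamma\sim N(\sqrt n,1)$.

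For $\gamma>0$, both maps take the value $\nabla f(x)+\gamma\|x\|v$. With $M=\nabla^2f(x)+vv^T$ and $m=\gamma\sqrt n$, their Jacobians are $M+W^TW$ and $M+m\Pi_x$. Applying Lemma 1 to $\left(\begin{smallmatrix}M&W^T\\-W&I\end{smallmatrix}\right)$ gives coefficients $c_k\ge0$ such that
$$
\mathbb E_W\det\nabla Z=\sum_{k\le n-1}\frac{(n-1)!}{(n-1-k)!}c_k,\qquad \det\nabla\widetilde Z=\sum_km^kc_k .
$$
Multiply each sum by the corresponding density of $\gamma$. The ratio of the $k$th terms is then
$$
A_n\frac{e^{-m}m^{n-1-k}}{(n-1-k)!},\qquad A_n=\frac{\sqrt{2\pi}\,e^{n/2}\,\Gamma(n)}{n^{(n-1)/2}\,2^{n/2-1}\,\Gamma(n/2)} .
$$
The remainder in Stirling's formula is decreasing, so $A_n\le2\sqrt{\pi n}$. Every Poisson$(m)$ probability is at most $\min\{1,(2\mathrm em)^{-1/2}\}$ [3]. Hence the ratio is at most $\Omega(\gamma)$. For any probability density $\psi$, we conclude that
$$
\mathbb E\Big[\psi(Z(x))\det\nabla Z(x)\frac{\phi(\tilde g)}{\Omega(\gamma)}\Big]\le\mathbb E\big[\psi(\widetilde Z(x))\det\nabla\widetilde Z(x)\,\phi(g)\big].
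$$
Integrate over $x$ and change variables. The right side becomes $\mathbb E\phi(g)$. The left side becomes the left side of (11) for the penalty $f-\langle\rho,\cdot\rangle$, where $\rho\sim\psi$ is independent of $G$.

For the original $f$, add $\epsilon\|\theta\|^2$, take a Moreau envelope, and apply the preceding bound. Then send $\rho$, the envelope parameter and $\epsilon$ to zero, in that order. The minimizers converge to the least-norm solution. Fatou's lemma gives (11) for bounded continuous $\phi\ge0$, and regularity of measures extends it to Borel $\phi$. ∎

### A.2 General Losses

Condition on the pairs $(S_i,y_i)$, and put $S=(S_i)_{i\le n}$. Write $\Delta=\langle e,\Delta\rangle e+x$ with $x\perp e$. The restriction $G$ of $X$ to $e^\perp$ is still standard Gaussian.

The map $v\mapsto u=(\ell_i'(v_i))_{i\le n}$ is a diffeomorphism onto an open box, so we regard $v$ as a function of $u$. When $F$ is differentiable, the optimality conditions are $Z=0$, where
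$$
Z(\Delta,u)=\big(n\nabla F(\Delta)+\langle S,u\rangle e+G^Tu,\ \ v-\langle e,\Delta\rangle S-Gx\big).
$$
Let $g\sim N(0,I_p)$ and $h\sim N(0,I_n)$ be independent. Define $\widetilde Z$ by the substitutions
$$
G^Tu\ \to\ \langle h,u\rangle x^\circ-\|u\|\Pi_eg,\qquad Gx\ \to\ \|x\|h-\langle g,x\rangle u^\circ .
$$
Call $(\Delta,u)$ *admissible* if $\langle g,x\rangle>0$ and $\langle h,u\rangle>0$.

**Lemma 2.** *Let $F$ be strongly convex with Lipschitz gradient, and let $\rho\in\mathbb R^{p+n}$ be an independent vector with a density. Let $(\Delta_\rho,u_\rho)$ solve $Z=\rho$. For every Borel set $A$,*
$$
\mathbb P(\Delta_\rho\in A)\le\sqrt{2\pi}\,\mathbb E\big[(\|g\|+\|h\|)\mathbf 1\{\widetilde Z=\rho\text{ has an admissible solution with }\Delta\in A\}\big].
$$

*Proof.* The equation $Z=\rho$ is the optimality condition after tilting $F$ and shifting the arguments of the losses. Hence $Z$ is a locally Lipschitz bijection onto $\mathbb R^{p+n}$. Two applications of (10) show that $\widetilde Z$ is strictly monotone, hence injective, on the admissible set.

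Fix a point with $x,u\ne0$ at which $\nabla^2F$ exists, and decompose
$$
G=\gamma u^\circ x^{\circ T}-u^\circ g_\perp^T+h_\perp x^{\circ T}+W,\qquad \Pi_eg=\alpha x^\circ+g_\perp,\qquad h=\beta u^\circ+h_\perp,
$$
where $W=\Pi_uG\Pi_x$. In each decomposition the components are independent standard Gaussians. If $\gamma=\beta-\alpha$, then $Z=\widetilde Z$ at this point, and
$$
\nabla Z=M+\begin{pmatrix}0&W^T\\-W&0\end{pmatrix},\qquad \nabla\widetilde Z=M+\begin{pmatrix}\beta\frac{\|u\|}{\|x\|}\Pi_e\Pi_x&0\\0&\alpha\frac{\|x\|}{\|u\|}\Pi_u\end{pmatrix}.
$$
The matrix $M$ depends on the Gaussian variables only through $(\gamma,g_\perp,h_\perp)$, and $M+M^T\succeq0$. By Lemma 1,
$$
\mathbb E_W\det\nabla Z=\sum_kk!\,c_{kk},\qquad \det\nabla\widetilde Z\ge\sum_k(\alpha\beta)^kc_{kk}\quad\text{if }\alpha,\beta>0 .
$$

The map $(\alpha,\beta)\mapsto(\gamma,s)=(\beta-\alpha,\alpha\beta)$ takes $(0,\infty)^2$ bijectively onto $\mathbb R\times(0,\infty)$. With $\varphi$ the standard normal density,
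$$
\sqrt{2\pi}(\alpha+\beta)\varphi(\alpha)\varphi(\beta)\,d\alpha\,d\beta=\varphi(\gamma)e^{-s}\,d\gamma\,ds .
$$
Since $k!=\int_0^\infty s^ke^{-s}ds$, the density $\psi$ of $\rho$ satisfies
$$
\mathbb E[\psi(Z)\det\nabla Z]\le\sqrt{2\pi}\,\mathbb E\big[(\alpha+\beta)\mathbf 1\{\alpha,\beta>0\}\psi(\widetilde Z)\det\nabla\widetilde Z\big].
$$
Integrate over $u$ and $\Delta\in A$, apply the area formula, and use $\alpha+\beta\le\|g\|+\|h\|$. ∎

## Appendix B. Proof of Theorem 1

The following lemma turns a comparison of laws into a coupling.

**Lemma 3.** *Let $T,\epsilon>0$ and $D\ge1$. Suppose that for all open $A$,*
$$
\mathbb P(\hat\theta\in A)\le D\big\{\mathbb P(\operatorname{dist}(\eta,A)\le\epsilon)+e^{-2T}\big\}^{1/2}.
$$
*Then under some coupling, $\|\hat\theta-\eta\|\le s:=2\epsilon+4\tau\sqrt{T/n}$ with probability at least $1-2De^{-T}$.*

*Proof.* By Strassen's theorem [24], it suffices to show that
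$$
\mathbb P(\hat\theta\in A)\le\mathbb P(\operatorname{dist}(\eta,A)\le s)+2De^{-T}
$$
for all closed $A$. If $\mathbb P(\operatorname{dist}(\eta,A)\le2\epsilon)\le e^{-2T}$, apply the hypothesis to the open $\epsilon$-neighborhood of $A$. Otherwise, Gaussian isoperimetry gives $\mathbb P(\operatorname{dist}(\eta,A)\le s)\ge1-e^{-2T}$. ∎

It remains to show that the auxiliary solution is close to $\eta$. One difficulty is that $\langle g,\eta-\theta^*\rangle$ need not concentrate when $p\gg n$. We therefore move $g$ to a nearby point where the relevant scalar equation holds.

### B.1 Proof of Part (a)

Put $T=t+\log(n+p)$, $\epsilon=\sqrt{T/n}$ and $b=\zeta\tau$.

*Step 1: constants.* We have $|U|\le|\ell_0'(0)|+L|aS_0+rH|$, so $U$ is uniformly sub-Gaussian. Let $\omega=\min_{|s|\le1}\ell_0''(V+s)>0$. Consider
$$
\zeta=\mathbb E\frac{\ell_0''(V)}{1+\nu\ell_0''(V)},\qquad b=(\mathbb EU^2)^{1/2},\qquad \min_{\|w\|=1}\mathbb E\big[\omega|w_1S_0+w_2H+w_3U|\big],
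$$
where the first identity follows from (4) by Gaussian integration by parts. All three quantities are continuous in $(a,r,\nu)$.

They are also positive. Indeed, if $U$ were linear in $(S_0,H)$, then so would be $V$. By (A2), the response would then be a function of $(S_0,H)$, hence of $S_0$, contradicting (A1). By compactness, all three are bounded above and below.

*Step 2: a good event.* Let $\langle\cdot,\cdot\rangle_n=n^{-1}\langle\cdot,\cdot\rangle$ on $\mathbb R^n$, and define
$$
\mathbf s(\Delta)=\big(\langle e,\Delta\rangle,\ \|x\|,\ \langle g,x\rangle/\sqrt n\big),\qquad \boldsymbol\pi(u)=\big(\langle S,u\rangle_n,\ \langle h,u\rangle_n,\ -\|u\|_n\big).
$$
Put $\mathbf s^*=(a,r,\nu b)$ and $\boldsymbol\pi^*=(\zeta(a-\mu),\zeta r,-b)$.

The continuous function $Y(g)=\langle g,\eta(g)-\theta^*\rangle/\sqrt n-\nu b$ has mean zero and variance at most $Cp$. By Cantelli's inequality, each of the sets $\{Y\ge-n^{-1/2}\}$ and $\{Y\le n^{-1/2}\}$ has probability at least $c/(np)$. By isoperimetry and the intermediate value theorem, with probability at least $1-\frac12e^{-2T}$ there is a point $g'$ with
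$$
\|g'-g\|\le C\sqrt T,\qquad |Y(g')|\le n^{-1/2}.
$$
Put $\Delta_2=\eta(g')-\theta^*$. Define $v_2,u_2$ by $u_{2i}=\ell_i'(v_{2i})$ and $v_2=aS+rh-\nu u_2$, and let $\omega_i$ be the corresponding copies of $\omega$.

Now apply Gaussian concentration, Bernstein's inequality and a finite net in $\mathbb R^3$. With probability at least $1-e^{-2T}$, the point $g'$ exists, $|\langle g,e\rangle|\le C\sqrt T$, $\|S\|_n,\|h\|_n\le2$, and
$$
\begin{gathered}
\|\mathbf s(\Delta_2)-\mathbf s^*\|+\|\boldsymbol\pi(u_2)-\boldsymbol\pi^*\|\le C\epsilon,\\
\frac1n\sum_i\omega_i|w_1S_i+w_2h_i+w_3u_{2i}|\ge c\|w\|\quad\text{for all }w\in\mathbb R^3.
\end{gathered}\tag{12}
$$

*Step 3: stability.* Suppose for now that $F$ is differentiable. On the good event, let $(\Delta_1,u_1)$ be an admissible zero of $\widetilde Z$. Write $\mathbf s_j=\mathbf s(\Delta_j)=(a_j,r_j,d_j)$, $\boldsymbol\pi_j=\boldsymbol\pi(u_j)$ and $\bar u_j=u_j/\|u_j\|_n$. The gradients of $F$ at $\Delta_1$ and $\Delta_2$ are
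$$
-\langle S,u_1\rangle_ne-\langle h,u_1\rangle_nx_1^\circ+\|u_1\|_n\frac{\Pi_eg}{\sqrt n}
\qquad\text{and}\qquad
-\zeta(a-\mu)e-\zeta x_2+b\frac{\Pi_eg}{\sqrt n}+O(\epsilon).
$$
Put $\mathcal D=\|x_1-x_2\|^2-(r_1-r_2)^2\ge0$. Monotonicity of $\nabla F$ and (10) give
$$
\big\langle\boldsymbol\pi_1-(\zeta(a-\mu),\zeta r_2,-b),\ \mathbf s_1-\mathbf s_2\big\rangle+\frac\zeta2\mathcal D\le C\epsilon\|\Delta_1-\Delta_2\|.\tag{13}
$$

On the loss side, $v_1=a_1S+r_1h-d_1\bar u_1$. Set
$$
\mathbf s'=(a,r,\nu\|u_2\|_n),\qquad \delta=\|\mathbf s_1-\mathbf s'\|,\qquad \mathcal B=\langle\boldsymbol\pi_1-\boldsymbol\pi_2,\mathbf s_1-\mathbf s'\rangle.
$$
By (10),
$$
\mathcal B\ge\langle u_1-u_2,v_1-v_2\rangle_n+\tfrac12d_1\|u_2\|_n\|\bar u_1-\bar u_2\|_n^2 .\tag{14}
$$
The product $(u_{1i}-u_{2i})(v_{1i}-v_{2i})$ is at least $(u_{1i}-u_{2i})^2/L$. Hence $\|\boldsymbol\pi_1-\boldsymbol\pi_2\|\le C\sqrt{\mathcal B}$.

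The same product is also at least $\omega_i\min\{|v_{1i}-v_{2i}|^2,|v_{1i}-v_{2i}|\}$. Apply the second line of (12) to the identity
$$
(a_1-a)S+(r_1-r)h-(d_1-\nu\|u_2\|_n)\bar u_2=v_1-v_2+d_1(\bar u_1-\bar u_2).
$$
Using (14) and $d_1\le C+\delta$, we obtain $c\delta\le\sqrt{L\mathcal B}+\mathcal B+C\sqrt{(1+\delta)\mathcal B}$. Thus $\delta\le C(\sqrt{\mathcal B}+\mathcal B)$.

By (12), the inner product in (13) differs from $\mathcal B$ by at most $C\epsilon(\sqrt{\mathcal B}+\delta+\epsilon)$. Moreover, $\|\Delta_1-\Delta_2\|\le\sqrt{\mathcal D}+\delta+C\epsilon$. Therefore
$$
\mathc�B+\tfrac\zeta2\mathcal D\le C\epsilon\big(\sqrt{\mathcal B}+\mathcal B+\sqrt{\mathcal D}+\epsilon\big).
$$
For $\epsilon\le c$, this gives $\mathcal B+\mathcal D\le C\epsilon^2$. Hence $\|\theta^*+\Delta_1-\eta(g)\|\le C\epsilon$.

*Step 4: conclusion.* Approximate $F$ as at the end of Section A.1, and use a vanishing level $\rho$ in Lemma 2. This tilts $F$ and shifts the losses by vanishing amounts. With the scalar parameters held fixed, $\Delta_2$, $u_2$ and the $\omega_i$ converge to their unperturbed values. So at each point of the good event, (12) eventually holds with adjusted constants, and Step 3 applies.

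Fatou's lemma and the Cauchy–Schwarz inequality now give the hypothesis of Lemma 3, with radius $C\epsilon$ and $D=\sqrt{2\pi}(\sqrt n+\sqrt p)$. This proves (8). ∎

### B.2 Proof of Part (b)

Rescale so that $\sigma=1$, and hence $1\le\tau\le K$. Regard $F$ as a function on the hyperplane $\{x=(\Delta,1)\}$. For $\xi\in\mathbb R^{p+1}$ and $b>0$, let $x_b(\xi)$ minimize $bq_\xi+F$ on this hyperplane, where
$$
q_\xi(x)=\frac{\tau^2+\|x\|^2}{2\tau}-\langle\xi,x\rangle .
$$
The map $x_b$ is $\tau$-Lipschitz. Put $b_*=\zeta\tau$. For $\xi\sim N(0,I_{p+1}/n)$, the vector $x_*=x_{b_*}(\xi)$ equals $(\eta-\theta^*,1)$. The equations (5) read $\mathbb E\|x_*\|^2=\tau^2$ and $\mathbb Eq_\xi(x_*)=b_*$.

*Step 1: replacing the mean by a median.* The function $q_\xi(x_b(\xi))$ is jointly continuous and nonincreasing in $b$. Its median is therefore unique, continuous and nonincreasing in $b$. As $b\downarrow0$, the point $x_b$ tends to the minimizer of $F$, so the median has a positive limit. Hence there is $b_0>0$ at which the median equals $b_0$.

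Let $\xi'$ be a nearest point to $\xi$ satisfying $q_{\xi'}(x_{b_0}(\xi'))=b_0$, and put $x_0=x_{b_0}(\xi')$. By isoperimetry on both sides of the median, $\sqrt n\|\xi-\xi'\|$ is stochastically dominated by $|N(0,1)|$.

Adding the strong convexity inequalities for $x_0$ and $x_*$ gives
$$
(b_0-b_*)\big(b_0-q_\xi(x_*)\big)+\frac{b_0+b_*}{2\tau}\|x_0-x_*\|^2\le\|\xi-\xi'\|\big(b_*\|x_0-x_*\|+|b_0-b_*|\,\|x_*\|\big).
$$
Taking expectations and using Young's inequality,
$$
(b_0-b_*)^2+\frac{b_0+b_*}{4\tau}\mathbb E\|x_0-x_*\|^2\le\frac{b_*\tau}n+\frac{\tau|b_0-b_*|}{\sqrt n}.
$$
Since $b_*\le\tau$, it follows that
$$
|b_0-b_*|\le\frac{2\tau}{\sqrt n},\qquad \mathbb E\|x_0-x_*\|^2\le\frac{12\tau^2}{n\bar\zeta}.
$$

Put $\epsilon_1=\sqrt{t/n}$ and $\epsilon=\sqrt{t/(n\bar\zeta)}$. Apply Gaussian concentration to $\|x_{b_0}(\xi)-x_*\|$ and to $\|x_*\|$. We obtain a set $\mathcal G_t$ of values of $\xi$, of probability at least $1-e^{-2t}$, on which
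$$
\|\xi-\xi'\|\le C\epsilon_1,\qquad \|x_0-x_*\|+\big|\|x_0\|-\tau\big|\le C\big(\epsilon_1+(n\bar\zeta)^{-1/2}\big).
$$
Write $\tau_0=\|x_0\|$. Since $(n\bar\zeta)^{-1}\le\epsilon_1\le1$, on $\mathcal G_t$ we also have
$$
\big|\tau_0-\langle\xi,x_0\rangle-b_0\big|\le\frac{(\tau_0-\tau)^2}{2\tau}+\tau_0\|\xi-\xi'\|\le C\epsilon_1 .\tag{15}
$$

*Step 2: stability.* Now take $\xi=\tilde g/\sqrt n$, with $\tilde g$ as in Section A.1, and suppose that $\xi\in\mathcal G_t$. Put $x_1=(\hat\theta-\theta^*,1)$ and $b_1=\hat\zeta\hat\tau$. By the definition of $\tilde g$, we have $b_1=\hat\tau-\langle\xi,x_1\rangle$, and $b_1(\xi-x_1^\circ)$ is a subgradient of $F$ at $x_1$. The subgradient $b_0(\xi'-x_0/\tau)$ at $x_0$ is within $Cb_0\epsilon$ of $b_0(\xi-x_0^\circ)$.

Let $\vartheta=\|x_1^\circ-x_0^\circ\|$. The hyperplane is at distance one from the origin, so $\|x_1-x_0\|\le\hat\tau\tau_0\vartheta$. Monotonicity, (10) and (15) give
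$$
(b_1-b_0)^2+\tfrac12(b_1\tau_0+b_0\hat\tau)\vartheta^2\le C\epsilon_1|b_1-b_0|+Cb_0\hat\tau\epsilon\vartheta .\tag{16}
$$

We claim that $\vartheta\le C'\epsilon$. If $\vartheta\ge4C\epsilon$, the last term in (16) can be absorbed. Then $|b_1-b_0|\le C\epsilon_1$ and
$$
\vartheta^2\le C\epsilon_1\frac{|b_1-b_0|}{b_1+b_0}\le C\min\{\epsilon_1,\epsilon_1^2/b_0\}\le C\epsilon^2 .
$$
The last step uses $b_0\ge\zeta/2$ when $\zeta\ge4/\sqrt n$, and $\epsilon_1\le4\epsilon^2$ otherwise. This proves the claim.

Comparing last coordinates gives $|1/\hat\tau-1/\tau_0|\le\vartheta$, so $\hat\tau\le C$ once $\epsilon\le c$. Since $b_0\le C\bar\zeta$, a further use of (16) yields
$$
\|x_1-x_{b_*}(\xi)\|\le C\epsilon,\qquad |b_1-b_*|\le C\epsilon_1 .\tag{17}
$$

*Step 3: change of measure.* We claim that for every Borel set $B\subseteq\mathbb R^{p+1}$ of standard Gaussian measure $P$,
$$
\mathbb P(\tilde g\in B)\le C\bar\zeta^{-1}\sqrt P .\tag{18}
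$$
If $\zeta\le C/\sqrt n$, this is immediate from (11). Otherwise, take $t_0=cn\zeta^2\ge1$. By (17), $\hat\zeta\ge c\zeta$ whenever $\tilde g/\sqrt n\in\mathcal G_{t_0}$. Hence (11) gives
$$
\mathbb P(\tilde g\in B)\le C\zeta^{-1/2}P+2\sqrt{\pi n}\,\min\{P,e^{-2t_0}\}.
$$
Since $\sqrt n\,e^{-t_0}\le C/\zeta$, the bound (18) follows.

Together, (17) and (18) verify the hypothesis of Lemma 3, with $T=t$, radius $C\epsilon$ and $D=C/\bar\zeta$. This proves (9). ∎

## Appendix C. Proof of Proposition 1

As in [5, 9], we use a convex program over square-integrable functions $\Delta=\Delta(g)$. Write $\|\cdot\|_{L^2}$ for the $L^2$-norm, and put $d=\mathbb E\langle g,\Delta\rangle/\sqrt n$.

(a) Minimize
$$
\tfrac12(\tau-d)_+^2+\mathbb EF(\Delta),\qquad \tau=(\sigma^2+\|\Delta\|_{L^2}^2)^{1/2}.
$$
Since $F$ grows at least linearly, $\mathbb E\|\Delta\|$ is bounded on sublevel sets. For large $B$, splitting according to whether $\|g\|\le B$ gives $d\le B\,\mathbb E\|\Delta\|/\sqrt n+\frac12\|\Delta\|_{L^2}$. So sublevel sets are bounded in $L^2$, and a minimizer exists.

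At a minimizer, $\tau>d$. Otherwise $\Delta$ would minimize $F$ pointwise, so it would be constant and $d$ would vanish. With $\zeta=1-d/\tau$, the optimality condition is $\zeta(\tau g/\sqrt n-\Delta)\in\partial F(\Delta)$. This is exactly (3) together with (5). Uniqueness follows because $\tau-d$ is strictly convex in $\Delta$.

(b) Put $a=\mathbb E\langle e,\Delta\rangle$. Over $\Delta$, a scalar $r$, and a square-integrable function $W$ of $(S_0,\ell_0,H)$, minimize
$$
\mathcal J=\mathbb E[\ell_0(aS_0+rH-W)-\ell_0(0)]+\mathbb E[F(\Delta)-F(0)]
$$
subject to $\|\Delta-ae\|_{L^2}\le r$ and $\|W\|_{L^2}\le d$.

Let $s^2=a^2+r^2$ and $\mathcal E=\mathcal E(\theta)$. Suppose that $s\le\sigma/(2L)$. Since $\theta^*$ minimizes the population risk, $\mathbb E[\ell_0(aS_0+rH)-\ell_0(0)]\ge\kappa_0s^2$, where $\kappa_0>0$ depends only on the model. Also, $\|\ell_0'(aS_0+rH)\|_{L^2}\le3\sigma/2$. By (6),
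$$
\mathbb E[F(\Delta)-F(0)]\ge2\sigma d-s\sqrt{\mathcal E}-\mathcal E .
$$
Convexity of $\ell_0$ now gives
$$
\mathcal J\ge\kappa_0s^2+\tfrac12\sigma d-s\sqrt{\mathcal E}-\mathcal E .
$$
For small $\mathcal E$, the right side is positive at $s=\sigma/(2L)$. The convex set $\{\mathcal J\le0\}$ contains the origin, so it lies in $\{s^2+d\le C\mathcal E\}$. In particular, a minimizer exists.

Slater's condition holds. Let $m,b\ge0$ be the multipliers of the two constraints, and put $V=aS_0+rH-W$ and $U=\ell_0'(V)$. For small $\mathcal E$, we have $\|U\|_{L^2}\ge\sigma/2$. The stationarity conditions give the following.

- In $W$: we have $b\ge\|U\|_{L^2}$, with equality if $d>0$, and $W=\nu U$ with $\nu=d/\|U\|_{L^2}$.
- In $r$: we have $m=\mathbb E[HU]=\zeta r$, where $\zeta:=\mathbb E[\ell_0''(V)/(1+\nu\ell_0''(V))]>0$.
- In $\Delta$: we have $bg/\sqrt n-\mathbb E[S_0U]e-\zeta(\Delta-ae)\in\partial F(\Delta)$.

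Thus $\theta^*+\Delta$ is the denoiser (3), with $\tau=b/\zeta$ and $\mu=a-\mathbb E[S_0U]/\zeta$. It follows that $d>0$, so $b=\|U\|_{L^2}$ and (4) holds. ∎

## References

1. Amelunxen, D., Lotz, M., McCoy, M. B. and Tropp, J. A. (2014). Living on the edge: phase transitions in convex programs with random data. *Inf. Inference* **3**.
2. Asgari, K., Montanari, A. and Saeed, B. (2025). Local minima of the empirical risk in high dimension: general theorems and convex examples. Preprint.
3. Barbour, A. D., Holst, L. and Janson, S. (1992). *Poisson Approximation*. Oxford Univ. Press.
4. Bayati, M. and Montanari, A. (2012). The LASSO risk for Gaussian matrices. *IEEE Trans. Inform. Theory* **58**.
5. Bellec, P. C. and Koriyama, T. (2023). Existence of solutions to the nonlinear equations characterizing the precise error of M-estimators. Preprint.
6. Bellec, P. C. and Kuchibhotla, A. K. (2019). First order expansion of convex regularized estimators. *NeurIPS*.
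7. Bellec, P. C., Lecué, G. and Tsybakov, A. B. (2018). Slope meets Lasso: improved oracle bounds and optimality. *Ann. Statist.* **46**.
8. Bellec, P. C. and Zhang, C.-H. (2023). Debiasing convex regularized estimators and interval estimation in linear models. *Ann. Statist.* **51**.
9. Celentano, M., Montanari, A. and Wei, Y. (2023). The Lasso with general Gaussian designs with applications to hypothesis testing. *Ann. Statist.* **51**.
10. Cheng, C. and Montanari, A. (2024). Dimension free ridge regression. *Ann. Statist.* **52**.
11. Federer, H. (1969). *Geometric Measure Theory*. Springer. (Section 3.2 gives the area formula used in Appendix A.)
12. Godsil, C. D. and Gutman, I. (1981). On the matching polynomial of a graph. In *Algebraic Methods in Graph Theory*.
13. Gordon, Y. (1985). Some inequalities for Gaussian processes and applications. *Israel J. Math.* **50**.
14. Han, Q. (2023). Noisy linear inverse problems under convex constraints: exact risk asymptotics in high dimensions. *Ann. Statist.* **51**.
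15. Javanmard, A. and Montanari, A. (2018). Debiasing the Lasso: optimal sample size for Gaussian designs. *Ann. Statist.* **46**.
16. Lecué, G. and Mendelson, S. (2018). Regularization and the small-ball method I: sparse recovery. *Ann. Statist.* **46**.
17. Lecué, G. and Shang, Z. (2026). Sharp convergence rate of the estimation error of LASSO via the Feature Space Decomposition method. arXiv:2610.30622.
18. Louart, C. (2026). A central limit theorem for regularized M-estimators. arXiv:2608.15034.
19. Miolane, L. and Montanari, A. (2021). The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. *Ann. Statist.* **49**.
20. Negahban, S. N., Ravikumar, P., Wainwright, M. J. and Yu, B. (2012). A unified framework for high-dimensional analysis of M-estimators with decomposable regularizers. *Statist. Sci.* **27** 538–557.
21. Oymak, S., Thrampoulidis, C. and Hassibi, B. (2013). The squared-error of generalized LASSO: a precise analysis. *Allerton Conference*.
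22. Reeves, G. (2025). Dimension-free bounds for generalized first-order methods via Gaussian coupling. Preprint.
23. Stojnic, M. (2013). A framework to characterize performance of LASSO algorithms. Preprint.
24. Strassen, V. (1965). The existence of probability measures with given marginals. *Ann. Math. Statist.* **36**.
25. Sur, P. and Candès, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. *Proc. Natl. Acad. Sci. USA* **116**.
26. Thrampoulidis, C., Abbasi, E. and Hassibi, B. (2018). Precise error analysis of regularized M-estimators in high dimensions. *IEEE Trans. Inform. Theory* **64**.
27. van de Geer, S. (2014). Weakly decomposable regularization penalties and structured sparsity. *Scand. J. Stat.* **41**.
28. Wainwright, M. J. (2019). *High-Dimensional Statistics: A Non-Asymptotic Viewpoint*. Cambridge Univ. Press.
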